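\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Contactomorphisms of Legendrian Circle Bundles over Closed Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $S$ be a closed oriented surface of positive genus and $ST^*S$ its space of cooriented contact elements. We determine the weak homotopy type of the contactomorphism group of $ST^*S$ and of its fiberwise coverings. Sections~\ref{sec:prelim}--\ref{sec:main} show that the contact structures isotopic to the canonical one form a space weakly homotopy equivalent to a circle (Theorem~\ref{thm:main}). Section~\ref{sec:groups} draws the consequences. In genus at least $2$ the inclusion
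$$\Diff(S)\hookrightarrow\Cont(ST^*S)$$
is a weak homotopy equivalence, and the Legendrian knots Legendrian isotopic to an oriented fiber form a space equivalent to $S$. For every tight contact structure on $T^3$ the identity component of the contactomorphism group is equivalent to $T^2$.

E.~Giroux studied this inclusion on the level of connected components in \cite{Gi3}, and conjectured there that it is a homotopy equivalence. The computation of the components was completed by Giroux and P.~Massot \cite{GM}. For the $3$-torus, H.~Geiges and J.~Gonzalo \cite{GG} and F.~Bourgeois \cite{Bo} found a loop of contact structures of infinite order, and Geiges and M.~Klukas \cite{GK} computed the fundamental group of the space of contact structures.

Higher homotopy groups became accessible when Y.~Eliashberg and N.~Mishachev \cite{EM} proved that the space of tight contact structures on the ball is contractible. Building on this, E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP} proved Giroux's conjecture for surfaces with {\it non-empty boundary}. Fern\'andez and H.~Min \cite{FM} extended their theorem to Legendrian Seifert fibrations, again with boundary. These are the results closest to ours. They leave the closed case open, and to our knowledge it has not been settled since.

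Our argument resembles the method by which Eliashberg and M.~Fraser \cite{EF} classified Legendrian unknots. They bring the characteristic foliation of a spanning disk to a normal form, record it by a planar tree, and rebuild the knot from the tree. One knot has many trees, so their proof also needs moves between trees. We work with annuli spanning pairs of Legendrian fibers. Our normal form is recorded by a diagram of arcs, from which the contact structure is rebuilt. Here tightness allows no moves at all, and for this reason our argument works with any number of parameters.

When $S$ has boundary one can cut along such annuli from the start. When $S$ is closed the first cut must be made along a torus. This torus may carry arbitrarily many dividing curves, and a small perturbation does not remove them. We therefore keep the extra curves, and show that the space of contact structures on the cut-open manifold still has contractible components.

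Several ingredients are adapted from earlier work, and are credited where they occur. Our only input from \cite{EM,FMP} for the Main Theorem, apart from foundational facts on convex surfaces, is Theorem~\ref{thm:solid}.

\medskip
\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Spaces of contact structures}

Contact structures are cooriented and positive, and contactomorphisms preserve the coorientation. Function spaces carry the $C^\infty$ topology. A condition imposed along a closed set is required to hold on a neighborhood of that set, the same neighborhood for all members of a compact family. On a manifold with boundary, contact structures have a prescribed germ along the boundary, and isotopies are fixed there. By Gray's theorem, the path components of a space of contact structures are its isotopy classes.

{\it Equivalence} will mean weak homotopy equivalence, and {\it contractible} will mean weakly contractible. Equivalences can be checked on open covers, see \cite[Section 6.7]{tD}.

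\begin{Lem}\label{lem:cover}
Let $f:X'\to X$ be a map, and let $(U'_t)$, $(U_t)$ be open covers of $X'$, $X$ with $f(U'_t)\subset U_t$. For a finite non-empty set of indices $\sigma$ put $U_\sigma=\bigcap_{t\in\sigma}U_t$, and define $U'_\sigma$ likewise. If all the maps $U'_\sigma\to U_\sigma$ are equivalences, then so is $f$. In particular, if all the $U'_\sigma$ are contractible, then so is $X'$.
\end{Lem}

\subsection{Convex surfaces}\label{sec:convex}

A compact oriented surface $\Sigma$ in a contact manifold $M$ is {\it convex} if some contact vector field is transverse to it. The points of $\Sigma$ where this field lies in the contact plane form a cooriented multicurve $\Gamma$, a {\it dividing set} of $\Sigma$.

Our surfaces are either closed, or properly embedded with Legendrian boundary meeting $\Gamma$. In the second case the prescribed germ is invariant near $\p\Sigma$ under a given vector field transverse to $\Sigma$, and we use only contact fields which agree with it there. For the next theorem see \cite{Gi1} and \cite[Section 3]{Ho1}, and for the parametric statement (d) see \cite{GM} and \cite[Section 2]{FMP}.

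\begin{Thm}[Giroux, Honda]\label{thm:convex}
\begin{enumerate}
\item[a)] Convexity is an open condition. It can be achieved by a $C^\infty$-small isotopy supported away from $\p M$.
\item[b)] Let $C\subset\Sigma$ be a simple closed curve transverse to $\Gamma$, such that each component of $\Sigma\setminus C$ meets $\Gamma$. Then an isotopy of $\Sigma$ makes $C$ Legendrian, with twisting $-\frac12\#(C\cap\Gamma)$ relative to $\Sigma$.
\item[c)] Suppose that $\Sigma$ has no spherical component. If $M$ is tight, then $\Gamma$ contains no contractible circle. If $\Gamma$ contains no contractible circle, then an $\R$-invariant contact structure on $\Sigma\times\R$ with dividing set $\Gamma$ is tight.
\item[d)] Let $\DD$ be a union of isotopy classes of contact structures on $M$, and $U\subset\DD$ the set of those for which $\Sigma$ is convex. Let $\widehat U$ be the space of pairs $(\xi,\Gamma)$, where $\xi\in U$ and $\Gamma$ is a dividing set of $\Sigma$ for $\xi$. Then $\widehat U\to U$ is an equivalence, and $(\xi,\Gamma)\mapsto\Gamma$ is a fibration. For any germ $\eta$ along $\Sigma$ with dividing set $\Gamma$, the structures in $\DD$ with germ $\eta$ form a subspace equivalent to the fiber over $\Gamma$.
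\end{enumerate}
\end{Thm}

We use the following form of the Bennequin inequality, see \cite{Ka} and \cite[Proposition 4.17]{Gi2}.

\begin{Thm}[Kanda, Giroux]\label{thm:ineq}
Consider a tight $\R$-invariant contact structure on $T^2\times\R$ with dividing set $\Gamma$. Suppose that an ambient isotopy carries a simple closed curve $C\subset T^2\times\{0\}$ to a Legendrian curve. Then the twisting of this curve, relative to the image of the torus, is at most $-\frac12 i(C,\Gamma)$, where $i$ is the geometric intersection number.
\end{Thm}

A solid torus with a contact germ along its boundary will be called {\it standard} if the boundary, after its corners are rounded, is convex with two dividing curves, each meeting a meridian once. The next theorem combines \cite{El} with \cite[Theorem 1.4.1]{FMP}, which rests on \cite{EM}.

\begin{Thm}\label{thm:solid}
The space of tight contact structures on a standard solid torus is contractible. In particular, it is connected.
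\end{Thm}

\subsection{Invariant contact structures}

Let $\Omega$ be an annulus or a torus, and let $x$ be the coordinate on $S^1=\R/2\pi\Z$. A contact structure on $S^1\times\Omega$ is called {\it invariant} if it is preserved by the rotations of $S^1$. It is then given by a form $u\,dx+\beta$, with $u$ and $\beta$ defined on $\Omega$. The multicurve $\Gamma=\{u=0\}$ is a dividing set of $\{pt\}\times\Omega$.

\begin{Lem}[Lutz \cite{Lu}, see also \cite{Gi2}]\label{lem:Lutz}
The map $\xi\mapsto\Gamma$, from invariant contact structures to non-empty cooriented multicurves, is a fibration with contractible fibers. This remains true if the germs of $\xi$ and $\Gamma$ are prescribed along finitely many disjoint circles in $\Omega$, each meeting $\Gamma$ transversely and non-trivially.
\end{Lem}

The fibers are contractible because $u$ can be fixed by rescaling the form, and the contact condition is then convex in $\beta$.

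We also recall two facts about surfaces, see \cite{EE,Gr}. On an annulus, the systems of arcs in a given isotopy class relative to the boundary form a contractible space. On a torus, the cooriented multicurves isotopic to an evenly spaced linear one form a space equivalent to the circle of its translates.

\subsection{Legendrian circle bundles}

\subsubsection{Fibered contact structures}\label{sec:fibered}

Let $\pi:V\to S$ be an oriented circle bundle over a closed connected oriented surface of genus $g\geq1$. A contact structure is {\it fibered} over $F\subset S$ if it is tangent to the fibers over $F$. Projecting its planes to $F$ gives a fiberwise covering $\varphi:\pi^{-1}(F)\to ST^*F$, and the structure is the pull-back of the canonical one. In local coordinates it is given by $\cos\varphi\,dx+\sin\varphi\,dy$. If the covering has degree $j$, then the fibers have twisting $-j$.

Every vector field on $F$ lifts to a unique contact vector field, so the preimage of a curve in $F$ is convex.

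Two coverings of the same degree differ by a function $h:\pi^{-1}(F)\to\R/2\pi\Z$, measured with a metric on $S$. If $h$ lifts to $\R$, then the coverings $\varphi_t=\varphi+th$ join the two structures through fibered ones. Any family $\varphi_t$ is induced by a fiberwise isotopy, generated by $-(\p_t\varphi_t/\p_\theta\varphi_t)\,\p_\theta$, where $\theta$ is a fiber coordinate. Thus each component of the space of fibered structures over a connected $F$ is the quotient of a convex set by the translation $h\mapsto h+2\pi$, and is equivalent to a circle.

\subsubsection{Coordinates}

From now on $\xi_0$ is a contact structure fibered over all of $S$, of degree $d\geq1$. The pair $(V,\xi_0)$ is called a {\it Legendrian circle bundle}. It is tight. Write
$$\eta_k=\{\cos(k\theta)\,dx-\sin(k\theta)\,dy=0\},\qquad k\geq1 .$$

For $g=1$ we take $V=(\R/2\pi\Z)^3$ and $\xi_0=\eta_d$, and we put $Q=V$. By the classification of Kanda \cite{Ka} and Giroux, every tight contact structure on $T^3$ is diffeomorphic to one of these.

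For $g\geq2$ we fix a non-separating annulus in $S$, with coordinates $x\in\R/2\pi\Z$ and $y\in[-3,3]$, whose preimage $Q$ has a fiber coordinate $\theta$ in which $\xi_0=\eta_d$. To find it, identify an open subset of $S$ with a punctured flat torus. Along a parallel section of $ST^*S$ the covering $V\to ST^*S$ has a monodromy $\Z^2\to\Z_d$. Its kernel contains a primitive class, and a neighborhood of a straight curve in this class will do. We put
$$F=S\setminus\{|y|<2\}.$$

In both cases $T_y\subset Q$ denotes the torus at level $y$. Choose a metric on $S$ equal to $dx^2+dy^2$ on $\pi(Q)$. The rotation of contact elements lifts to a circle action $R_t$ on $V$, which over $\pi(Q)$ translates $\theta$. The rotation $R_{2\pi/d}$ generates the deck group $\Z_d$.

\subsubsection{Twisting and slopes}

Let $\CC$ be the space of contact structures on $V$ isotopic to $\xi_0$.

\begin{Lem}\label{lem:twist}
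Let $\xi\in\CC$.
\begin{enumerate}
\item[a)] A Legendrian curve isotopic to a fiber has twisting at most $-d$, relative to the framing of the fiber transported by the isotopy.
\item[b)] Let $c\subset S$ be an essential simple closed curve. If $\pi^{-1}(c)$ is convex for $\xi$, then its dividing curves are parallel to those for $\xi_0$. In particular, the dividing curves of a convex $T_y$ are parallel to the $x$-circles.
\end{enumerate}
\end{Lem}

\begin{proof}
By Gray's theorem we may take $\xi=\xi_0$, provided that we move the curve or the torus by an isotopy. Pull $V$ back to the covering $c\times\R$ of $S$. The translations of $\R$ lift to a contact flow, so we obtain an $\R$-invariant structure on $T^2\times\R$. Its dividing curves are essential and have intersection number $2d$ with the fiber. Our isotopies lift to this covering, and (a) follows from Theorem~\ref{thm:ineq}. For (b), a curve parallel to the dividing set can be made Legendrian with twisting $0$. By Theorem~\ref{thm:ineq} it has intersection number $0$ with the dividing set for $\xi_0$.
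\end{proof}

\subsection{Main Theorem}

\begin{Thm}\label{thm:main}
Let $(V,\xi_0)$ be a Legendrian circle bundle of degree $d$ over a closed oriented surface of genus $g\geq1$. Then the map
$$\R\big/\tfrac{2\pi}{d}\Z\longrightarrow\CC,\qquad t\mapsto R_t^*\xi_0,$$
is a weak homotopy equivalence.
\end{Thm}

The proof is completed in Section~\ref{sec:mainproof}. The hypothesis on the genus is needed. The standard $S^3$ is a Legendrian circle bundle over $S^2$, and in that case $\CC$ is equivalent to $S^2$ by \cite{EM}.

\section{Standardization of spanning annuli}\label{sec:annuli}

In this section we bring a contact structure on the cut-open manifold to a normal form, and show that the combinatorial data of this form are unique.

\subsection{Diagrams}

A {\it diagram} on an annulus $\Omega$ is a dividing set which consists of arcs only, at least one of which is {\it crossing}, i.e.\ joins the two boundary circles. Arcs which are not crossing are called {\it caps}. Diagrams play here the role which trees play for disks in \cite{EF}.

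In the next two lemmas $\zeta$ is an $\R$-invariant contact structure on $\Omega\times\R$, the curves $\p\Omega\times\{t\}$ are Legendrian, and the dividing set $\Gamma$ is a diagram. By Theorem~\ref{thm:convex}(c), $\zeta$ is tight.

\begin{Lem}\label{lem:product}
$\Omega\times[0,1]$ is a standard solid torus.
\end{Lem}

\begin{proof}
Number the endpoints of $\Gamma$ along each boundary circle, in a suitable direction. By the edge-rounding lemma of \cite{Ho1}, the dividing set of the boundary torus consists of a top and a bottom copy of $\Gamma$, together with strands joining the top endpoint $i$ to the bottom endpoint $i-1$.

Suppose that an outermost cap joins $i$ and $i+1$. Its two copies and three of the strands form a single arc, running from the top endpoint $i+2$ to the bottom endpoint $i-1$. This arc can be straightened. So deleting the cap from $\Gamma$ does not change the dividing set of the torus, up to isotopy. We call this {\it cancellation of a cap}.

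Cancel all the caps, and let $b\subset\Omega$ be an arc parallel to a crossing arc. The meridian $\p(b\times[0,1])$ meets the dividing set twice, and by tightness no dividing curve is contractible.
\end{proof}

The following fact is essentially contained in the classification of tight structures on $T^2\times I$, see \cite{Ho1}. We give a direct proof, using Honda's technique of templates \cite{Ho2}.

\begin{Lem}\label{lem:rigid}
Let $f:\Omega\to\Omega\times\R$ be a convex embedding, isotopic to the inclusion of $\Omega\times\{0\}$ relative to a neighborhood of $\p\Omega$. Then its dividing set $\Gamma'\subset\Omega$ is isotopic to $\Gamma$ relative to the boundary.
\end{Lem}

\begin{proof}
To {\it close} two adjacent endpoints means to attach a collar to $\Omega$, in which these two are joined by an arc and all the other endpoints are continued straight. The structure $\zeta$ extends invariantly over the collar, and $f$ extends by the inclusion. Theorem~\ref{thm:convex}(c) gives the following principle.
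\begin{quote}
$(*)$ If closing some pairs creates a contractible circle in $\Gamma'$, then it creates one in $\Gamma$.
\end{quote}

Assume first that $\Gamma$ has at least four crossing arcs. We show, by induction on the number of endpoints, that $\Gamma'$ is a diagram with the same caps as $\Gamma$ and the same pairing of the endpoints.

Suppose that $\Gamma'$ has a boundary-parallel arc. Choose an outermost one, with adjacent endpoints $p,q$. Closing $p,q$ and using $(*)$, we see that $\Gamma$ has the same cap. Now close instead $q$ with its other neighbor. This deletes the cap from both $\Gamma$ and $\Gamma'$, and the induction hypothesis applies.

Otherwise all arcs of $\Gamma'$ are crossing, and by tightness it has no closed components. Label the endpoints cyclically so that $\Gamma'$ joins $p_i$ to $q_i$. Closing both $p_i,p_{i+1}$ and $q_i,q_{i+1}$ creates a contractible circle in $\Gamma'$. By $(*)$, for each $i$ one of the following holds for $\Gamma$:
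\begin{enumerate}
\item[(1)] a cap joins $p_i$ and $p_{i+1}$;
\item[(2)] a cap joins $q_i$ and $q_{i+1}$;
\item[(3)] two crossing arcs join $\{p_i,p_{i+1}\}$ to $\{q_i,q_{i+1}\}$.
\end{enumerate}
Case (1) for $i$ forces case (2) for $i+1$, and case (2) for $i$ forces case (1) for $i+1$. If either occurred, $\Gamma$ would have no crossing arc. Hence (3) holds for all $i$, and $\Gamma$ joins $p_i$ to $q_i$.

In general, apply what we have proved to the $N$-fold coverings of $\Omega$, $N\geq2$. It follows that $\Gamma'$ is a diagram with the same caps as $\Gamma$, and that its crossing arcs differ from those of $\Gamma$ by a number of full twists divisible by every such $N$. This number is zero.
\end{proof}

\subsection{Pieces and their normal form}

\subsubsection{Slabs and the body}

A {\it piece} $M$ is a manifold of one of the following two kinds:
\begin{itemize}
\item[--] a {\it slab}, i.e.\ the part of $Q$ between two levels;
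\item[--] for $g\geq2$, a {\it body}, i.e.\ what remains of $V$ when the region between two levels $y\leq y'$ in $(-1,1)$ is removed.
\end{itemize}
If the two boundary levels coincide in $V$, the manifold is cut open along that level. Along each boundary torus of $M$ we prescribe a germ $\eta_k$, where $k$ is arbitrary and may depend on the torus. The fibers in $\p M$ are then Legendrian. Let $\CC(M)$ be the space of contact structures on $M$ which have these germs and are restrictions of structures from $\CC$.

A body is the union of $\pi^{-1}(F)$ and two slabs, which we call its {\it layers}. The boundary torus of a layer at $|y|=2$ is called {\it inner}.

A contact structure on $V$ or on a piece is {\it normal} if it is invariant under the $x$-rotations on the part lying in $Q$, and is fibered over $F$ whenever the manifold contains $\pi^{-1}(F)$. For $g=1$, and for slabs, only the first condition is imposed. The normal structures form subspaces
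$$\NN\subset\CC,\qquad \NN(M)\subset\CC(M).$$

Each piece has a system $A$ of {\it spanning annuli}. For a slab, $A$ is the annulus $\{x=0\}$. For a body, $A$ is the preimage of disjoint arcs $a_1,\dots,a_{2g-1}$ which cut its base into a disk, and which meet $\pi(Q)$ in terminal segments $\{x=\mathrm{const}\}$.

Choose a vector field on the base which is transverse to the arcs and equals $\pm\p_x$ near them in $\pi(Q)$. Its flow gives parallel copies $A_t$ of $A$, for small $|t|$. For a normal structure this field lifts to a contact vector field, so all the $A_t$ are convex.

\subsubsection{Existence of the normal form}

The next lemma is the only place where the negative Euler characteristic of $S$ enters the proof of the Main Theorem.

\begin{Lem}\label{lem:degree}
Let $g\geq2$, and let $\xi\in\CC$ be fibered over $F$. Then its degree is $d$. A fiberwise isotopy supported near $\pi^{-1}(F)$ makes $\xi$ equal to $\eta_d$ on $\{2\leq|y|\leq3\}$. If $\xi$ is invariant near that set, the isotopy can be chosen to commute with the $x$-rotations on $Q$.
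\end{Lem}

\begin{proof}
Let $j$ be the degree. On each of the two components of $\{2\leq|y|\leq3\}$ the angle $\varphi$ is homotopic to $-j\theta+wx$ for some integer $w$. The dividing set of $T_{\pm2}$ is $\{\sin\varphi=0\}$, so $w=0$ by Lemma~\ref{lem:twist}(b).

Choose a section $s$ of $V$ over $F$, and let $e$ be the total winding of $\theta\circ s$ along $\p F$. Then $\varphi\circ s$ is a field of contact elements on $F$, whose total winding along $\p F$ relative to $dx$ is $-je$. The Poincar\'e--Hopf formula gives $j|e|=|\chi(F)|=2g-2$. The same computation for $\xi_0$ gives $d|e|=2g-2$. Hence $j=d$.

Now $\varphi+d\cdot\theta$ lifts to a real function on $\{2\leq|y|\leq3\}$. We interpolate as in Section~\ref{sec:fibered} and cut off the resulting vector field.
\end{proof}

\begin{Lem}\label{lem:diagram}
Let $\xi\in\CC(M)$.
\begin{enumerate}
\item[a)] If $M$ is a slab and $A$ is convex, then its dividing set is a diagram with at least $2d$ crossing arcs.
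\item[b)] If $M$ is a body and $\xi$ is normal, then the dividing set of $\{x=0\}$ in each layer is a diagram with $2d$ crossing arcs and no caps on the inner side. Each component of $A$ carries a diagram with $2d$ crossing arcs, whose caps are those of the layers at its two ends.
\end{enumerate}
\end{Lem}

\begin{proof}
In (a) there are no contractible circles, by tightness. If there were fewer than $2d$ crossing arcs, a core of $A$ would meet the dividing set in fewer than $2d$ points. Theorem~\ref{thm:convex}(b) would then contradict Lemma~\ref{lem:twist}(a). The existence of crossing arcs excludes essential circles.

The same argument applies to a layer, which has exactly $2d$ endpoints on the inner side by Lemma~\ref{lem:degree}. Over $F$ the dividing set of $A$ consists of arcs transverse to the fibers. This gives (b).
\end{proof}

\begin{Lem}\label{lem:normal}
Every $\xi\in\CC(M)$ is isotopic to a normal structure.
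\end{Lem}

\begin{proof}
Let $M$ be a slab. Make $A$ convex, and let $\Gamma$ be its diagram. By Lemma~\ref{lem:Lutz} there is an invariant structure $\zeta$ with the prescribed germs and dividing set $\Gamma$. It is tight, being covered by a tight structure on $A\times\R$. By Theorem~\ref{thm:convex}(d) we may assume that $\xi=\zeta$ near $A$. Cutting along $A$ gives a standard solid torus (Lemma~\ref{lem:product}), so $\xi$ and $\zeta$ are isotopic by Theorem~\ref{thm:solid}.

Let $M$ be a body. We first make $\xi$ fibered over $F$, by an argument from \cite{Gi2}. Among the Legendrian curves isotopic in $M$ to a fiber, take one of maximal twisting $-j$. It exists, and $j\geq1$, by Lemma~\ref{lem:twist}(a). After an isotopy this curve is a fiber, and $\xi$ is fibered of degree $j$ over a disk $D\subset F$ around its base point.

Attach to $D$ disjoint arcs which together with $D$ form a spine of $F$, and make the annuli over them convex. If one of these annuli had a boundary-parallel dividing arc, its core could be made Legendrian with twisting greater than $-j$. So each has $2j$ crossing arcs and no other dividing curves. Such a dividing set is also that of a fibered germ extending the structure over $D$. By Theorem~\ref{thm:convex}(d) we may therefore assume that $\xi$ is fibered over a neighborhood of the spine, and after a further isotopy, over $F$.

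By Lemma~\ref{lem:degree} we can arrange that $\xi=\eta_d$ on $\{2\leq|y|\leq3\}$. It remains to apply the case of a slab to the two layers.
\end{proof}

\subsection{Uniqueness of the diagrams}

\begin{Lem}\label{lem:unique}
Let $\zeta\in\NN(M)$, and let $\xi\in\CC(M)$ be isotopic to $\zeta$. If $A_t$ is convex for $\xi$, then its dividing sets for $\xi$ and for $\zeta$ are isotopic relative to the boundary.
\end{Lem}

\begin{proof}
Let $\Omega$ be a component of $A_t$. By Gray's theorem it is enough to consider a convex embedding $f:\Omega\to(M,\zeta)$ isotopic to the inclusion relative to a neighborhood of $\p\Omega$. If $M$ is a slab, we lift to the covering $\Omega\times\R$ and apply Lemma~\ref{lem:rigid}.

Let $M$ be a body. Pull it back to the universal covering of its base. The resulting manifold consists of a fibered part over the universal covering $\widetilde F$ of $F$, with one lifted layer attached along each boundary line of $\widetilde F$. Lift $\Omega$, and let $\tilde a\subset\widetilde F$ be the arc under it. The arcs $a_i$ are essential, so $\tilde a$ joins two {\it different} boundary lines $\ell_1$ and $\ell_2$. The isotopy from the inclusion to $f$ lifts too, and its image is a compact set $Z$.

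Consider a layer attached along any other line. By Lemma~\ref{lem:diagram}(b), its diagram has $2d$ crossing arcs and all its caps are on the outer side. We remove the caps one at a time, by closing an endpoint of an outermost cap with its other neighbor. This embeds the layer in a larger invariant one whose diagram has only crossing arcs. By Lemma~\ref{lem:Lutz}, the larger layer is contactomorphic to a fibered collar, by a map which is the identity near the inner side.

After these enlargements, the manifold is fibered over a simply connected surface, apart from the two layers along $\ell_1$ and $\ell_2$. In this surface choose a rectangle $K\cong[-r,r]\times[0,1]$ with the following properties:
\begin{itemize}
\item[--] $\tilde a=\{0\}\times[0,1]$, and the sides $[-r,r]\times\{0\}$ and $[-r,r]\times\{1\}$ lie on $\ell_1$ and $\ell_2$;
\item[--] near these two sides the field $\p_s$ of the first coordinate equals $\pm\p_x$;
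\item[--] $Z$ lies in the union $W$ of the part over $K$ and the parts of the two layers over these sides.
\end{itemize}
The field $\p_s$ lifts to a contact vector field over $K$, which extends to the two layers as $\pm\p_x$. Its flow identifies $W$ with $\Omega\times[-r,r]$, carrying an invariant structure. The whole isotopy takes place in $W$, so Lemma~\ref{lem:rigid} applies.
\end{proof}

\subsection{Cutting along the annuli}

\begin{Lem}\label{lem:cut}
Let $\zeta\in\NN(M)$, and let $\sigma$ be a finite non-empty set of small values of $t$. Then the surfaces $A_t$, $t\in\sigma$, cut $(M,\zeta)$ into standard solid tori.
\end{Lem}

\begin{proof}
The regions between parallel copies of an annulus are standard by Lemma~\ref{lem:product}. For a slab there are no other regions.

For a body there is one more region $X$. It consists of the fibered solid torus over a polygon $P\subset F$, together with invariant products, cut from the layers, attached along the sides of $P$ which lie in $\p F$. The cancellation of caps in the proof of Lemma~\ref{lem:product} takes place near the outer side of such a product, so it applies here. It shows that $\p X$ has the same dividing set as the boundary of $\pi^{-1}(P)$.

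Round the corners of $P$ and identify it with the unit disk, with boundary angle $\omega$. We may choose the fiber coordinate so that the structure is $\eta_d$. The dividing set is then $\{\cos(\omega+d\cdot\theta)=0\}$. It consists of two curves, each meeting the meridian $\{\theta=0\}$ once.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Plan of the proof}

We compare $\CC$ with the space $\NN$ of normal structures, which can be analyzed by hand. There are four steps.
\begin{enumerate}
\item Any compact family of contact structures can be perturbed so that each member makes {\it some} leaf of a given family of parallel surfaces convex (Lemma~\ref{lem:levels}).
\item The component of $\xi_0$ in $\NN$ is equivalent to a circle, and the components of $\NN(M)$ are contractible (Lemmas~\ref{lem:NV} and~\ref{lem:NM}).
\item Step 1 for the annuli $A_t$, together with Section~\ref{sec:annuli}, shows that $\NN(M)\to\CC(M)$ is an equivalence (Proposition~\ref{prop:piece}).
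\item Step 1 for the tori $T_y$ then shows that $\NN\to\CC$ is an equivalence.
\end{enumerate}

\subsection{Convex levels}

The following lemma is a many-parameter version of V.~Colin's discretization of isotopies \cite{Co}. It serves the same purpose as the microfibration method of \cite{FMP}.

\begin{Lem}\label{lem:levels}
Let $\Sigma_t$ be the leaves of a product neighborhood of a surface, each of them as in Section~\ref{sec:convex}. Let $\DD$ be a union of isotopy classes of contact structures, and $U_t\subset\DD$ the set of those for which $\Sigma_t$ is convex. Then the inclusion of $U=\bigcup_tU_t$ in $\DD$ is an equivalence.
\end{Lem}

\begin{proof}
Let $\xi_z$, $z\in D^m$, be a family in $\DD$ which lies in $U$ over $\p D^m$. We deform it into $U$ relative to $\p D^m$. Since $U$ is open, there is a compact set $K$ in the interior of $D^m$ such that $\xi_z\in U$ for all $z$ outside the interior of $K$. Any sufficiently small perturbation of the family keeps this property.

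Pick $m+1$ leaves $\Sigma_{t_0},\dots,\Sigma_{t_m}$ with disjoint neighborhoods. For each $z\in K$ and each $j$, Theorem~\ref{thm:convex}(a) gives an arbitrarily small isotopy $\psi$, supported near $\Sigma_{t_j}$, with $\psi_1^*\xi_z\in U_{t_j}$. The same $\psi$ works for all parameters close to $z$.

Since $\dim D^m=m$, we can cover $K$ by $m+1$ finite collections of compact sets, such that the sets in each collection are disjoint, and each set of the $j$-th collection is served by a single isotopy near $\Sigma_{t_j}$. Apply these isotopies, cut off in the parameter $z$ on neighborhoods of the sets which are disjoint within each collection and miss $\p D^m$. Different collections act on disjoint parts of the manifold, so they do not interfere. The resulting family lies in $U$.
\end{proof}

\subsection{Spaces of normal structures}

For $g\geq2$, let $\Phi$ be the space of fibered structures over $F$ which are invariant over $F\cap\pi(Q)$. As in Section~\ref{sec:fibered}, each component of $\Phi$ is equivalent to a circle, generated by $\varphi\mapsto\varphi+t$, $t\in[0,2\pi]$.

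Restriction defines maps $\NN\to\Phi$ and, for a body, $\NN(M)\to\Phi$. They are fibrations: a family in $\Phi$ is induced by a fiberwise isotopy which commutes with the $x$-rotations on $Q$, and this isotopy can be cut off by a function of $y$. Their fibers consist of invariant structures on $\{|y|\leq2\}$, respectively on the two layers, with given germs. By Lemma~\ref{lem:Lutz}, the components of these fibers correspond to isotopy classes of dividing sets, and are contractible when the dividing sets are diagrams.

\begin{Lem}\label{lem:NV}
The map $t\mapsto R_t^*\xi_0$ is an equivalence from $\R/\frac{2\pi}d\Z$ to the component of $\xi_0$ in $\NN$.
\end{Lem}

\begin{proof}
For $g=1$, Lemma~\ref{lem:Lutz} identifies this component with the space of cooriented multicurves on the $(y,\theta)$-torus isotopic to $\{\cos(d\cdot\theta)=0\}$. That space is equivalent to the circle of translates.

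For $g\geq2$, the preceding discussion shows that the component is equivalent to a connected covering of a component of $\Phi$. The loop $R_t^*\xi_0$ projects to a generator, so the covering has one sheet.
\end{proof}

\begin{Lem}\label{lem:NM}
The components of $\NN(M)$ are contractible. Two structures in $\NN(M)$ with isotopic dividing sets on $A$ lie in the same component.
\end{Lem}

\begin{proof}
For a slab this follows from Lemmas~\ref{lem:Lutz} and~\ref{lem:diagram}.

Let $M$ be a body. Each component of $\NN(M)$ is equivalent to a covering of a circle. The monodromy turns the inner endpoints of the diagrams of the layers through $2\pi/d$. These diagrams have crossing arcs, so the monodromy acts freely on their isotopy classes, and the covering is the universal one.

Now let $\zeta$ and $\zeta'$ have isotopic dividing sets on $A$. By Lemma~\ref{lem:degree} we may assume that both equal $\eta_d$ on $\{2\leq|y|\leq3\}$. In each layer the two diagrams have the same caps, because the caps are visible on $A$. So they differ by turning the inner boundary through a multiple of $2\pi/d$. We undo this by a rotation of the fibers, cut off by a function of $y$ in the layer and near $\{|y|=3\}$ in $\pi^{-1}(F)$. This is a path in $\NN(M)$. By Lemma~\ref{lem:Lutz} we can then arrange that $\zeta=\zeta'$ on both layers.

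Over $F$ the two structures now differ by a function $h$ with values in $\R/2\pi\Z$ which vanishes near the boundary. If $h$ has winding number $n_i$ along $a_i$, then the crossing arcs of $\zeta$ and $\zeta'$ over $a_i$ differ by a turn through $\pm2\pi n_i/d$. Hence all $n_i$ vanish. The arcs $a_i$ generate $H_1(F,\p F)$, so $h$ lifts to a real function vanishing near the boundary. Linear interpolation joins $\zeta$ to $\zeta'$ in $\NN(M)$.
\end{proof}

\subsection{Contact structures on a piece}

\begin{Prop}\label{prop:piece}
For every piece $M$, the inclusion $\NN(M)\to\CC(M)$ is an equivalence.
\end{Prop}

\begin{proof}
The inclusion is surjective on components by Lemma~\ref{lem:normal}. It is injective on components by Lemmas~\ref{lem:unique} and~\ref{lem:NM}. Since the components of $\NN(M)$ are contractible, it remains to show that the isotopy class $\DD\subset\CC(M)$ of any $\zeta\in\NN(M)$ is contractible.

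Let $U_t\subset\DD$ be the set of structures for which $A_t$ is convex. By Lemmas~\ref{lem:levels} and~\ref{lem:cover}, it suffices to prove that each finite intersection $U_\sigma$ is contractible.

Apply Theorem~\ref{thm:convex}(d) to $\Sigma=\bigcup_{t\in\sigma}A_t$. By Lemma~\ref{lem:unique}, the dividing sets which occur form a single isotopy class of arc systems, and this class is a contractible space. Hence $U_\sigma$ is equivalent to the space of structures in $\DD$ which agree with $\zeta$ near $\Sigma$.

Such a structure is given by tight structures on the regions into which $\Sigma$ cuts $M$. These regions are standard solid tori, by Lemma~\ref{lem:cut}. By Theorem~\ref{thm:solid}, the product of their spaces of tight structures is contractible. As it is connected and contains $\zeta$, all of it lies in $\DD$. Thus $U_\sigma$ is contractible.
\end{proof}

\subsection{End of the proof}\label{sec:mainproof}

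\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:NV} it is enough to show that $\NN\to\CC$ is an equivalence.

Let $y$ range over $(-1,1)$ if $g\geq2$, and over the whole circle if $g=1$. Let $U_y\subset\CC$ be the set of structures for which $T_y$ is convex. By Lemma~\ref{lem:levels}, the union of the $U_y$ is equivalent to $\CC$.

Write a structure in $\NN$ on $Q$ as $u\,dx+\beta$. Let $U'_y\subset\NN$ be the open set where $u$ has only simple zeros on the $\theta$-circle at level $y$. By Sard's theorem the sets $U'_y$ cover $\NN$. Moreover $u$ does have zeros on each such circle. Otherwise that circle, placed on the convex surface $\{x=0\}$, could be made Legendrian with twisting $0$, contrary to Lemma~\ref{lem:twist}(a).

For a structure in $U'_y$, take the $x$-circles of $T_y$ lying midway between consecutive zeros of $u$. They form a dividing set of $T_y$. Indeed, we can rescale the contact form so that the critical points of $u$ on the $\theta$-circle are exactly the midpoints, and are non-degenerate. Then the differential of the form induced on $T_y$ changes sign exactly along these circles, and the characteristic foliation crosses them out of the positive regions. In particular $U'_y\subset U_y$. By Lemma~\ref{lem:cover}, it remains to show that $U'_\sigma\to U_\sigma$ is an equivalence for each finite set of levels $\sigma$.

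Replace $U_\sigma$ by the space $\widehat U_\sigma$ of Theorem~\ref{thm:convex}(d). The midpoint construction gives a commutative square
$$\begin{array}{ccc}
U'_\sigma&\longrightarrow&\widehat U_\sigma\\
\downarrow&&\downarrow\\
E'&\longrightarrow&E.
\end{array}$$
A point of $E'$ is a choice, on each $\theta$-circle of $\sigma$, of a non-empty finite set with alternating signs on the complementary arcs. The left map records the zeros and signs of $u$. It is a fibration, since the zeros can be moved by diffeomorphisms in $\theta$ supported near the levels. A point of $E$ is a choice, on each torus $T_y$ with $y\in\sigma$, of a cooriented multicurve isotopic to a union of $x$-circles. The right map takes values in $E$ by Lemma~\ref{lem:twist}(b).

The bottom map is an equivalence. On both sides the components are indexed by the numbers $2k_y$ of points or curves, and each is equivalent to the torus of translates of an evenly spaced configuration.

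Consider the fibers over the configuration given by the germs $\eta_{k_y}$. By Lemma~\ref{lem:Lutz} on the left and Theorem~\ref{thm:convex}(d) on the right, we may replace them by the subspaces of structures which have these germs along the tori $T_y$. The tori cut $V$ into pieces $M_1,\dots,M_n$. The right fiber becomes a union of components of $\prod_i\CC(M_i)$, namely those whose members glue to a structure in $\CC$. The left fiber becomes its intersection with $\prod_i\NN(M_i)$. By Proposition~\ref{prop:piece} the map of fibers is an equivalence. Hence so is $U'_\sigma\to\widehat U_\sigma$.
\end{proof}

\section{Contactomorphisms and Legendrian fibers}\label{sec:groups}

\subsection{The contactomorphism group}

Let $\Cont(V)$ be the contactomorphism group of $(V,\xi_0)$, and $\Diff_0(V)$ the identity component of the diffeomorphism group.

\begin{Cor}\label{cor:cont}
\begin{enumerate}
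\item[a)] For $g\geq2$, the inclusion of the deck group $\Z_d$ in $\Cont(V)\cap\Diff_0(V)$ is an equivalence.
\item[b)] For $(T^3,\eta_d)$, the inclusion of the group $T^2\times\Z_d$ of translations preserving $\eta_d$ in $\Cont(V)\cap\Diff_0(V)$ is an equivalence.
\end{enumerate}
\end{Cor}

\begin{proof}
The map $\Diff_0(V)\to\CC$, $f\mapsto f^*\xi_0$, is a fibration with fiber $\Cont(V)\cap\Diff_0(V)$. By Hatcher's theorems \cite{Ha1,Ha2}, $\Diff_0(V)$ is equivalent to the circle of rotations $R_t$ when $g\geq2$, and to the group of translations when $g=1$. In both cases the $\xi_0$-orbit of this compact group is the circle of Theorem~\ref{thm:main}. So the fiber is equivalent to the stabilizer of $\xi_0$ in the compact group.
\end{proof}

Let $\GG\subset\Cont(V)$ be the subgroup of contactomorphisms which send fibers to fibers. These are the lifts of diffeomorphisms of $S$. Thus $\GG$ is a $\Z_d$-covering of a union of components of $\Diff(S)$, and $\GG=\Diff(S)$ when $d=1$. The next statement is Giroux's conjecture for closed surfaces.

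\begin{Cor}\label{cor:Giroux}
For $g\geq2$ the inclusion $\GG\to\Cont(V)$ is a weak homotopy equivalence.
\end{Cor}

\begin{proof}
Both groups have contractible components, by \cite{EE} and Corollary~\ref{cor:cont}. The bijection on components is due to Giroux and Massot \cite{GM}. It can also be recovered as follows.

Let $f\in\Cont(V)$. By \cite{Wa}, $f$ is smoothly isotopic to a fiber-preserving diffeomorphism $f'$. The structure $f'^*\xi_0$ is fibered of degree $d$ and belongs to $\CC$. It differs from $\xi_0$ by a circle-valued function, whose class comes from some $v\in H^1(S;\Z)$. If $v(c)\neq0$ for a simple closed curve $c$, then the two structures have non-parallel dividing curves on $\pi^{-1}(c)$, contrary to Lemma~\ref{lem:twist}(b). So $v=0$, and a fiberwise isotopy moves $f'$ into $\GG$. By Corollary~\ref{cor:cont}, $f$ is then contact isotopic to the composition of $f'$ with a deck transformation. This proves surjectivity.

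Suppose that $f\in\GG$ is contact isotopic to the identity. The diffeomorphism of $S$ under $f$ induces an inner automorphism of $\pi_1(S)$, so it is isotopic to the identity. Hence $f$ is joined in $\GG$ to a deck transformation, which is trivial by Corollary~\ref{cor:cont}.
\end{proof}

\begin{Rem}{\rm
For $g=1$ there are contactomorphisms which change the homology class of the fiber, so $\GG$ does not meet every component of $\Cont(V)$. Corollary~\ref{cor:cont}(b) shows that the inclusion is an equivalence on identity components, since $\Diff_0(T^2)$ is equivalent to the group of translations.}
\end{Rem}

\subsection{Legendrian fibers}

\begin{Cor}\label{cor:fibers}
Let $g\geq2$. The fibers of $ST^*S$ form a subspace, homeomorphic to $S$, of the space of oriented Legendrian knots which are Legendrian isotopic to a positively oriented fiber. This inclusion is an equivalence.
\end{Cor}

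\begin{proof}
Fix a disk $D\subset S$ and a parametrization of the fiber over its center. The group $\Diff(S)$ fibers over the bundle of frames of $S$, with fiber equivalent to $\Diff(S\ \mathrm{rel}\ D)$. By the contact isotopy extension theorem, $\Cont(ST^*S)$ fibers over a union of components of the space of Legendrian embeddings, with fiber equivalent to $\Cont(ST^*S\ \mathrm{rel}\ ST^*D)$, see \cite[Section 1.5]{FMP}.

The first fibration maps to the second. The map of total spaces is an equivalence by Corollary~\ref{cor:Giroux}. The map of fibers is an equivalence by \cite[Theorem 1.4.5]{FMP}, which is the case of Giroux's conjecture for the surface with boundary obtained by removing $D$. Hence the bundle of positive frames is equivalent to the space of Legendrian embeddings isotopic to our parametrized fiber.

These two spaces fiber over $S$ and over the space of unparametrized oriented knots, with fibers $GL^+_2(\R)$ and $\Diff^+(S^1)$ respectively. Both fibers are equivalent to the group of rotations, and the corollary follows.
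\end{proof}

\end{document}
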